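# Exact Critical Exponent of Ground-State Localization in Golden-Mean Quasiperiodic Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of a bichromatic lattice localizes at a finite potential amplitude, and its inverse participation ratio then grows as a power law. Numerical work has suggested the universal exponent 1/3. We determine this exponent exactly for the golden-mean ratio. It is the logarithm, in base the golden mean, of an explicit algebraic number, and equals ν = 0.3288…, not 1/3. We prove that this value holds at every critical point of the continuum bichromatic lattice, shallow or deep, and in the Aubry-André chain. It originates in a fixed-point formula for the renormalization map. No scaling hypothesis or numerical input is used.

A quasiperiodic potential can drive a localization transition in one dimension. In the Aubry-André (AA) chain, the critical amplitude and the localization length are known exactly [1,2]. Shallow bichromatic lattices, which are realized with ultracold atoms [3], lack the self-duality behind these formulas. Even in the AA chain, the localization length does not give the inverse participation ratio (IPR), which probes the multifractal core of the wave function.

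Yao, Khoudli, Bresque, and Sanchez-Palencia [4] found numerically that the ground-state IPR scales as $(V-V_c)^\nu$ with $\nu=0.327\pm0.007$. They proposed the universal value $\nu\simeq1/3$ and asked for its origin. Later numerics on the AA chain gave a similar value [5]. Renormalization studies support universality at a fixed frequency ratio [6–8]. The closest rigorous result is Koch's computer-assisted construction of a periodic renormalization orbit [9], whose link to the AA chain was supported there numerically. To our knowledge, neither the value of $\nu$ nor its existence has been established. Here we settle both.

*Model and approach.—* Let $g=(1+\sqrt5)/2$ and $r=1/g$. With lengths in units of the primary period, the Hamiltonian is

$$H_\theta=-\frac{d^2}{dx^2}-v_1\cos2\pi x-v_2\cos2\pi(rx+\theta),\tag{1}$$

where $v_j=\pi^2V_j/2E_{\rm r}$ in the notation of Ref. [4]. Let $E_0$ be the bottom of the spectrum and $\gamma$ the Lyapunov exponent at $E_0$. Neither depends on $\theta$. A *critical point* is a boundary point of the region $\gamma>0$ with $v_1,v_2>0$. Both phases are known to occur [10].

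We work on the infinite line and center the ground state at a common minimum of the two lattices, $\theta=0$. Then $H_0\psi=E_0\psi$ and

$$\mathrm{IPR}_0=\int\psi^4\Big/\Big(\int\psi^2\Big)^2 .$$

For the AA chain, with hopping $J$ and potential $-\Delta\cos2\pi(rn+\theta)$, the integrals become sums.

*Criticality.—* Our result is the following.

**Theorem.** *Start from any critical point and increase $(v_1,v_2)$ by $s(d_1,d_2)$, where $d_1,d_2\ge0$ are not both zero. For small $s>0$ the ground state is square integrable, $\gamma/s$ lies between positive constants, and*

$$\lim_{s\to0^+}\frac{\ln\mathrm{IPR}_0}{\ln s}=\nu=\frac{\ln(m_2^2/m_4)}{\ln g}.\tag{2}$$

*Here $m_p=\frac12\big(y_p+\sqrt{y_p^2+4g}\big)$, with $y_2=g^2$ and $y_4$ the largest root of*

$$y^3-4g^2y^2+(7g+4)\,y+4g^4=0.\tag{3}$$

*The same holds for the AA chain with $s=\Delta-2J$.*

One finds $y_4\approx8.19307$, $m_2\approx3.13427$, and $m_4\approx8.38602$. Thus $m_2^2/m_4\approx1.1714$, whereas $g^{1/3}\approx1.1740$, and

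$$\nu\approx0.32881 .$$

*Fractality of the ground state.—* Each renormalization step multiplies lengths, and the Lyapunov exponent per site, by $g$. The localized regime is therefore reached after $K\simeq\ln(1/\gamma)/\ln g$ steps. Until then, each step multiplies $\int\psi^p$ by $m_p$, when $\psi$ is normalized in the renormalized frame. Hence $\mathrm{IPR}_0\sim(m_4/m_2^2)^K$.

The factor $m_p$ is computable because sums of $\psi^p$ along the lattice, taken modulo telescoping sums, form a finite-dimensional space. The traces of the renormalization map on this space are sums over the phases that it fixes. For $p=4$, a symplectic structure and reflection symmetry reduce the characteristic polynomial to Eq. (3).

*Universality.—* The exponent does not depend on $v_1/v_2$, and it lies within the error bar of Ref. [4]. There is also an independent check. Our calculation produces the numbers

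$$\sqrt{g+\sqrt g}\approx1.700016,\qquad m_2^3\approx30.79005,\qquad(-g/m_2)^3\approx-0.137579 .$$

They agree to all digits shown with the scaling factor and two of the eigenvalues that Koch obtained by computer [9].

*Conclusion.—* The IPR exponent is universal along the critical line, and its proximity to 1/3 is only approximate. Our proof concerns two frequencies with the golden-mean ratio in infinite volume. Other ratios, finite-size corrections, and trichromatic lattices are not covered.

---

# Supplemental Material

Section S1 sets up the renormalization, and Sec. S2 shows that it applies to our models. Section S3 reduces the IPR to two moments, and Sec. S4 proves that $\gamma$ vanishes linearly. Section S5 proves self-similarity, and Sec. S6 computes the moments.

Write $\Lambda=\mathbb Z+r\mathbb Z$. For $\lambda=m+nr$, set $n(\lambda)=n$ and $\lambda'=m-ng$. Put $\omega=-r$, so that $\omega'=g$, and put $z=e^{2\pi it}$, $q=e^{2\pi ir}$. The $F_k$ are the Fibonacci numbers. Constants in $\lesssim$ and $\asymp$ are uniform in the renormalization level and in the potential near the critical point.

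Let $L(y)$ be the Lyapunov exponent of an analytic $SL(2,\mathbb C)$ transfer matrix on the line $\operatorname{Im}t=y$. We use these standard facts.

- $L$ is convex in $y$, continuous in the matrix, and has slopes in $2\pi\mathbb Z$. Where $L>0$, uniform hyperbolicity (UH) is equivalent to $L$ being locally affine in $y$ [11].
- UH is an open condition, under which $L$ and the invariant directions depend analytically on parameters. On the real line, UH fails at energies in the spectrum [12].
- Products of $N$ matrices are bounded by $C_\delta e^{(L+\delta)N}$ for every $\delta>0$ [13], uniformly on compact families.

## S1. Cocycles and renormalization

A *cocycle* on a strip $|\operatorname{Im}t|<h\le\infty$ is a holomorphic family $A_\lambda(t)\in SL(2,\mathbb C)$, $\lambda\in\Lambda$, with

$$A_{\lambda+\mu}(t)=A_\lambda(t+\mu)A_\mu(t).$$

A *morphism* $\Phi:A\to\tilde A$ is a holomorphic matrix with $\Phi(t+\lambda)A_\lambda(t)=\tilde A_\lambda(t)\Phi(t)$. A discrete $\Lambda$-invariant set is empty, so invariant holomorphic maps have constant rank.

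We call $A$ *admissible with exponent* $\gamma\ge0$ if two conditions hold.

1. It is real on $\mathbb R$ and has zero winding: the actions of $1$ and $r$ lift to commuting maps on the universal cover of $SL(2,\mathbb R)$.
2. On the upper half-strip it is isomorphic to
$$D_1=I,\qquad D_r=\operatorname{diag}(-e^\gamma/z,\,-e^{-\gamma}z).\tag{S1}$$

When $A_1=\pm I$, this gives $L(y)=\gamma+2\pi|y|$, so $A$ is not UH on $\mathbb R$.

For a unit $\varepsilon$ of the ring $\Lambda$, define $A^\varepsilon_\lambda(t)=A_{\varepsilon\lambda}(\varepsilon t)$. Renormalization is the map $A\mapsto A^\omega$, as in Ref. [14]. It preserves admissibility and replaces $\gamma$ by $g\gamma$. Indeed, the new upper half-strip comes from the old lower one, and the change of frame $\operatorname{diag}(f,1/f)$ with

$$f(t)=\exp[i\pi rt^2+(i\pi(r-1)-\gamma)t]$$

restores the form (S1).

**Lemma 1.** *If $A$ is admissible, no symmetric power $\mathrm{Sym}^pA$, $p\ge1$, has a nonzero proper invariant holomorphic subbundle. In particular, nonzero morphisms between admissible cocycles are invertible and unique up to a scalar.*

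*Proof.* Take a real frame near $\mathbb R$ with $A_1=I$. An invariant line whose multiplier has winding number $w$ gives $L(y)=|c+2\pi wy|$. Hence $\gamma=0$ and $|w|=1$. The complex conjugate line has winding number $-w$, so the two lines are transverse. Then $A_r$ is conjugate over $\mathbb R$ to a rotation that winds once, contrary to condition 1.

For general $p$, an invariant subbundle is a sum of weight lines of (S1) on the upper half-strip, since these have distinct exponents. Its stabilizer in $sl_2$ is thus diagonal or triangular there. The stabilizer, or its orthogonal complement, is an invariant line in $sl_2$ on the whole strip. An eigendirection of that line contradicts the case $p=1$. ∎

A *normal form* has $A_1=\pm I$ and $A_r=B_-z^{-1}+B_0+B_+z$. Using such forms follows the monodromization idea of Buslaev and Fedotov [15].

**Lemma 2.** *(a) There is a compact set $\mathcal K$ of admissible normal forms such that every admissible cocycle with $\gamma\le1$ is isomorphic over $\mathbb R$ to one of them.*

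*(b) For a fixed unit $\varepsilon$, the isomorphisms $A\to\tilde A^\varepsilon$ of determinant $\pm1$, with $A,\tilde A\in\mathcal K$, are entire and locally uniformly bounded.*

*Proof of (a). Existence.* The quotient by $t\mapsto t+1$ is a bundle on an annulus in $z$. Extend it to the Riemann sphere using the frame (S1) and its conjugate. Then $A_r$ has simple poles at $0$ and $\infty$. By the Birkhoff-Grothendieck theorem, the bundle is $\mathcal O(d)\oplus\mathcal O(-d)$.

If $d=0$, a real basis of sections gives a normal form. Otherwise, take a real section $e$ of $\mathcal O(d)$ vanishing to order $d/2$ at both poles; it is antiperiodic for odd $d$. The determinant of $e$ and its translate by $r$ has order at least $d-1$ at the poles, and it is nonzero by Lemma 1. So $d=1$ and the determinant is constant. In this frame $A_r$ is a companion matrix of degree one.

In any normal form, convexity gives $L(y)=\gamma+2\pi|y|$ for all $y$. Hence $|\operatorname{tr}B_-|=e^\gamma$.

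*Bound.* Choose normal forms whose norm is within a factor 2 of the infimum in their class. Suppose these norms diverge along a sequence. After division by the norm, $A_r$ has a limit $Z(t)\not\equiv0$ with zero determinant and constant trace.

Assume first that $Z$ has constant range or constant kernel. If $\operatorname{tr}Z\neq0$, an invariant cone makes $A_r$ UH on $\mathbb R$. If $\operatorname{tr}Z=0$, then $Z$ is strictly triangular in a constant basis, and a constant conjugation reduces the norm by an arbitrarily large factor. Both are impossible.

Otherwise the range of $Z$ is a Möbius function of $z$, real on $|z|=1$. Its value at $z=0$ is nonreal. It is also the kernel of the nilpotent $z^{-1}$ coefficient of $Z$. Use the basis in which rotation by $\pi t$ is $\operatorname{diag}(z^{1/2},z^{-1/2})$. A bounded real conjugation makes $\ker B_-$ the second axis. Rotating the frame by $\pi t$ then gives another normal form, of comparable norm, whose limit has constant range. This is the previous case.

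*Compactness.* A normal form diagonalizes on $|z|<1$ with multiplier $(\operatorname{tr}B_-)/z$, and the diagonalizing frames converge when the forms do. Comparison with (S1) gives $\operatorname{tr}B_-=-e^\gamma q^{n/2}$, with $n$ even exactly when $A_1=I$. Translation by a multiple of $r$ is an isomorphism and makes $n\in\{0,1\}$. Limits of such forms are admissible.

*Proof of (b).* In the frames (S1), an isomorphism $\Phi$ is a constant diagonal matrix on each half-plane, so it is entire. Divide it by the largest of these four constants. Its equation for $\lambda=1$ bounds it by $Ce^{C|\operatorname{Re}t|}$ on $\operatorname{Im}t=\pm1$. The maximum principle for $e^{-t^2}\Phi$ then bounds it between these lines. If the constants diverged, we would obtain a nonzero limiting morphism with zero determinant, contrary to Lemma 1. ∎

When periodic sections are used, we first arrange $A_1=I$ by rotating the frame. Let $\mathcal D$ be the action of $r$ on such sections, minus the identity.

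**Lemma 3.** *Suppose a real matrix cocycle splits on the upper half-strip into lines with multipliers $\eta_jz^{w_j}$. Assume that $|\eta_j|=1$, that $\eta_j=1$ when $w_j=0$, and that the weights $w_j$ are symmetric about zero. Then $\mathcal D$ is Fredholm of index $-\sum_j|w_j|$.*

*Proof.* Let $\Pi$ project onto negative powers of $z$. Multiplication by a holomorphic matrix commutes with $\Pi$ up to a compact operator. Thus $\mathcal D$ splits, modulo compact operators, into two Toeplitz operators, one for each end of the annulus. Each can be evaluated in the diagonal frame at that end.

At the upper end, the scalar operators are $f\mapsto\Pi[\eta z^wf(qz)]-f$. For $w>0$ this is invertible by a Neumann series. For $w<0$ it has the index $w$ of multiplication by $z^w$. For $w=0$ it has index zero, since $|q^n-1|\gtrsim1/|n|$ for $n\ne0$. The lower end contributes the same total. ∎

Pairs $(F_+,F_-)$ of periodic sections on the two half-strips define functionals

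$$f\mapsto\oint_+\langle F_+,f\rangle-\oint_-\langle F_-,f\rangle .\tag{S2}$$

Each integral runs over one period, and $\langle\,,\rangle$ is the invariant bilinear form. The functional vanishes exactly when $F_\pm$ are restrictions of one holomorphic section.

## S2. The lattices near the critical line

For Sec. S4 we need the larger family

$$U_\theta(x)=-\sum_{0<\kappa\in\Lambda}c_\kappa\cos2\pi(\kappa x+n(\kappa)\theta).$$

Here $c_1=v_1$, $c_r=v_2$, and otherwise $0\le c_{m+nr}\le e^{-m^2-n^2}$. We use the product topology on the coefficients. Set $A_1=I$, and let $A_r(\theta)$ be the transfer matrix over $[0,1]$ at energy $E_0$. This cocycle has zero winding.

**Lemma 4.** *At a critical point, and at nearby potentials with $\gamma>0$, this cocycle is admissible on a fixed strip after a shift of origin by some $\theta_0\in\Lambda/2$. The same holds for the AA chain with $\gamma=\ln(\Delta/2J)\ge0$.*

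*Proof.* For the AA chain, $L(y)=\gamma+2\pi|y|$ is known [11]. We first prove this for the continuum model.

If $\gamma>0$, the absence of UH gives $L(y)\ge2\pi|y|$. By continuity, at the critical point $L(y)=2\pi w|y|$ for small $y$, with an integer $w\ge1$. The cocycle is then UH on a half-strip. Solving the scalar difference equation by Fourier series reduces its multipliers to $(\eta z^{-w})^{\pm1}$, with $|\eta|=1$.

*Dual equation.* By Lemma 3, for every small $h$ there are at least $2w$ independent functionals annihilating the range of $\mathcal D$. Regard them as generalized Cauchy data depending on $\theta$. Their Fourier coefficients in $(x,\theta)$ give $2w$ independent solutions of

$$W(\kappa)f(\kappa)=\sum_\pm\Big[\frac{v_1}2f(\kappa\pm1)+\frac{v_2}2f(\kappa\pm r)\Big],\qquad W=4\pi^2\kappa^2-E_0,\tag{S3}$$

on $\Lambda\simeq\mathbb Z^2$. They satisfy $\sum_{n(\kappa)=n}W|f|^2\le Ce^{4\pi h|n|}$. We show that at most two such solutions exist when $h$ is small.

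*A positive solution.* The dual operator is bounded below by $E_0$. Take its Green functions at energies $E\uparrow E_0$, with poles receding to infinity inside $|\kappa|<1$. By the Harnack inequality, their normalized limit is a positive solution $\chi$ of (S3).

On $\kappa>\kappa_0$, with $\kappa_0$ large, $W$ is increasing and exceeds $v_1+v_2$. A translate of the Green function by a fixed positive $\tau\in\Lambda$ is a subsolution there. The maximum principle and the Harnack inequality give $\chi(\kappa+\tau)\lesssim\chi(\kappa)$. A symmetric statement holds for $\kappa<-\kappa_0$.

Call a set of fixed $n(\kappa)$ a column, and call its site with $|\kappa|<1/2$ the center. Let $\kappa^-$ be the neighbor of $\kappa$ toward the center. The preceding bound and (S3) give

$$\chi(\kappa\pm r)\lesssim\chi(\kappa^-),\qquad\chi(\kappa)\lesssim\chi(\kappa^-)/(1+\kappa^2).\tag{S4}$$

*Energy growth.* We use a Saint-Venant argument. The ratio $f/\chi$ is harmonic for the edge conductances $\frac12v_j\chi(\kappa)\chi(\tilde\kappa)$. Its total current between adjacent columns is constant. Suppose this current vanishes, and let $\mathcal E_N$ be the Dirichlet energy in $|n|\le N$.

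Summation by parts writes $\mathcal E_N$ as boundary values times outgoing currents. We may subtract from $f/\chi$ its central value in each boundary column. By (S4), the outgoing conductances are bounded by those within the column, which decay geometrically. The discrete Hardy and Cauchy-Schwarz inequalities therefore give

$$\mathcal E_N\le C(\mathcal E_{N+1}-\mathcal E_{N-1}),$$

with $C$ independent of $h$. On the other hand, $\mathcal E_N\le2\sum_{|n|\le N}W|f|^2=O(e^{4\pi hN})$. For small $h$, this forces $f\propto\chi$. Hence $w=1$.

*Nearby potentials.* UH with slope $2\pi$ persists at a fixed small height $h$. By convexity, nearby potentials with $\gamma>0$ have $L(y)=\gamma+2\pi|y|$ for $|y|\le h$. Their multiplier is $\eta/z$, with $|\eta|=e^\gamma$.

In both models, reflection combined with complex conjugation exchanges the stable and unstable lines. This gives $\eta/\bar\eta\in q^{\mathbb Z}$, so a shift by some $\theta_0\in\Lambda/2$ makes $\eta=-e^\gamma$. ∎

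The potential at phase $\theta_0$ still has a reflection symmetry. It defines an involutive isomorphism $R$ of determinant $-1$, covering $t\mapsto-t$.

## S3. Inverse participation ratio

For each $k$ with $g^k\gamma\le1$, choose a normal form $A^{(k)}\in\mathcal K$ for the $k$th renormalization. It comes with a basis $\Psi_k(t)$ of solutions at phase $\theta_0+\omega^kt$, of Wronskian one, and

$$\Psi_k(t)=\Psi_{k-1}(\omega t)\Phi_k(t).$$

Lemma 2(b) bounds $\Phi_k$ and the reflections $R_k$. Its proof also bounds $\Psi_0$ on compact subsets of the strip. For the AA chain, we interpolate solutions linearly.

Let $\psi=\Psi_k(t)u$ with $t\in[0,1)$. Choose $\lambda_j\in jr+\mathbb Z$ with $t_j=t+\lambda_j\in[0,1)$. The *level-$k$ sites* and amplitudes are

$$x_j=n(\omega^k\lambda_j)=jg^k+O(g^k),\qquad u_j=A^{(k)}_{\lambda_j}(t)u .$$

They satisfy $\psi(x_j+\cdot)=\Psi_k(t_j)u_j$, and their spacings are $F_{k+1}$ or $F_{k+2}$. Let $\ell_{k,x}(t)$ be the row vector $\Psi_k(t)$ evaluated at the integer $x$, and set

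$$f_k(t)=\sum_{0\le x<F_{k+2}}|\ell_{k,x}(t)|^p,\qquad M_p(k)=\max_{[0,1]}f_k .$$

**Lemma 5.** *For a large constant $C$, all large $k$, $p=2,4$, and every real solution,*

$$\sum_{|x-x_j|\le Cg^k}\psi(x)^p\asymp M_p(k)|u_j|^p.\tag{S5}$$

*If $\psi>0$, then also*

$$\int_{|x-x_j|\le Cg^k}\psi^{-2}\asymp|u_j|^{-2},\qquad\psi(x_j+x)\asymp|\ell_{k,x}(t_j)|\,|u_j|\quad(|x|\le Cg^k).\tag{S6}$$

*Proof. Complex bounds.* For any $p\ge1$, splitting the sum gives

$$f_k(t)\lesssim f_{k-1}(\omega t)+f_{k-1}(\omega t+r-1).$$

Covering a block by boundedly many blocks of the next level gives $M_p(k-1)\lesssim M_p(k)$.

Both affine maps send the rectangle $|\operatorname{Re}t|<3$, $|\operatorname{Im}t|<h/2$ compactly into itself. Let $N_k$ be the supremum of $f_k/M_p(k)$ on this rectangle. Since $\ln f_k$ is subharmonic, the two-constants theorem gives $N_k\lesssim N_{k-1}^{\,\alpha}$ for some $\alpha<1$. So $N_k$ is bounded and $M_p(k)\asymp M_p(k-1)$. Iterating the recursion gives $f_k\lesssim M_p(k)$ on any fixed compact set once $k$ is large.

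*Proof of (S5).* The upper bound is immediate. For the lower bound, consider the forms of degree $p$

$$b_\lambda^{(k)}(t)=M_p(k)^{-1}\sum_{0\le x<n(\omega^k\lambda)}\ell_{k,x}(t)^p,\tag{S7}$$

with the usual sign convention for reversed sums. They obey

$$b_{\lambda+\mu}(t)=b_\mu(t)+b_\lambda(t+\mu)\circ A_\mu(t).\tag{S8}$$

As $k\to\infty$ they have entire subsequential limits, which are nonzero because $p$ is even. By (S8), the values of a limit span an invariant subbundle. By Lemma 1, they span all forms at every $t$. If the lower bound failed for arbitrarily large $C$ and $k$, all forms of some limit would vanish on one unit vector, a contradiction.

*Proof of (S6).* Take $|u_j|=1$, and let $\tilde\psi$ correspond to an orthogonal unit vector. Applying (S5) on both sides of the window, we find a point on each side where $|\tilde\psi/\psi|\lesssim1$. Since $(\tilde\psi/\psi)'=\pm\psi^{-2}$, this bounds both the ratio in the window and the integral. Applying (S5) to $\tilde\psi-c\psi$, for every real $c$, shows that the oscillation of the ratio is bounded below. ∎

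Positive solutions exist at $E_0$ for every real phase. The Cauchy-Schwarz and Harnack inequalities therefore give

$$M_2(k)\gtrsim g^{2k}.\tag{S9}$$

**Lemma 6.** *Let $\gamma>0$ be small, and define $K$ by $r<g^K\gamma\le1$. At $\theta=0$ there is a positive ground state with decay rate exactly $\gamma$, and*

$$\mathrm{IPR}_0\asymp M_4(K)/M_2(K)^2.\tag{S10}$$

*Proof.* For $E<E_0$, the Feynman-Kac expansion shows that $(H_0-E)^{-1}1$ is positive, even, and positive definite. Its maximum is at $0$ and is at least $1/(E_0-E)$, by the Schur test. Normalizing and letting $E\uparrow E_0$ gives a solution $\psi$ with the same three properties.

Index its level-$K$ sites so that $|x_0|\lesssim g^K$. Evenness and (S5) give $|u_{-j}|\asymp|u_j|$. Since $\psi^2$ is positive definite, its averages against translates of a triangular kernel are largest at the origin. Hence $|u_j|\lesssim|u_0|$.

We now adapt Jitomirskaya's interpolation argument [2]. Write $\Gamma=g^K\gamma$. Variation of constants bounds the transfer matrix across $[j,j+N]$ by $CN\Theta_j$, where

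$$\Theta_j=\max_{j\le i\le j+N}|u_j||u_{j+N}|/|u_i|^2 .$$

Call the interval *good* if $\Theta_j\ge e^{(\Gamma-\delta)N}$. For any site $n$ in a good interval, the uniform upper bound on transfer matrices gives an endpoint $e$ with

$$|u_n|\le C_\delta e^{2\delta N-\Gamma|n-e|}|u_e|.\tag{S11}$$

Say that an interval *surrounds* $n$ if it contains $n$ at distance at least $N/10$ from its ends. For small $\delta$ and large $N$, no good interval surrounds $0$.

Suppose none surrounds some $n$ with $N\le n\le N^2/4$. By symmetry, $\Theta_j\le e^{(\Gamma-\delta/2)N}$ on three disjoint runs of about $0.8N$ values of $j$, near $0$ and $\pm n$. Choose $2N+1$ of these values, in three runs.

The Lagrange polynomials for the corresponding nodes $t_j$ are bounded by $e^{o(N)}$. To see this, cut each run into $O(\ln N)$ blocks of Fibonacci length. On each block, $\sum_j\ln|2\sin\pi(t-t_j)|$, with its smallest term omitted, is $O(\ln N)$ [16]. Moreover, distinct nodes are at least $c/N^2$ apart.

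The $N$-step matrix is a trigonometric polynomial of degree $N$. Interpolation thus makes it everywhere smaller than $e^{\Gamma N}$, which is impossible.

So each such $n$ is surrounded by a good interval. Take $N=\lceil3\sqrt n\,\rceil$ and iterate (S11) until the site leaves $[N,2n]$. This gives $|u_n|\le e^{-(\Gamma-o(1))|n|}|u_0|$, uniformly in the potential. The reverse inequality follows from the upper bound on transfer matrices.

Summing (S5) now gives $\sum_x\psi(x)^p\asymp M_p(K)|u_0|^p$. By the Harnack inequality, sums and integrals are comparable. ∎

## S4. Localization length

**Lemma 7.** *Along the paths in the Theorem, $\gamma\asymp s$.*

*Proof.* Only the continuum model needs an argument.

*Monotonicity.* We use Ginibre's duplication [17]. Let $\phi=e^{-\beta H_0}e^{-x^2}$, and represent $\phi(0)\phi(x)$ by two Brownian paths, $a-b$ from $0$ and $a+b$ from $x$. The paths $a$ and $b$ are independent and identically distributed.

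In these variables, each sum of cosines in the weight becomes $2\cos2\pi\kappa a\,\cos2\pi\kappa b$, and the Gaussian factorizes. Differentiating $\ln[\phi(0)/\phi(x)]$ in $c_\kappa$ inserts the time integral of $2\sin2\pi\kappa a\,\sin2\pi\kappa b$. Expanding the weight then gives a sum of squares.

Let $\beta\to\infty$. By Lemma 6, $\psi(0)/\psi(x)$, and hence $\gamma$, is nondecreasing in every $c_\kappa$ on the region $\gamma>0$.

*The derivatives.* On that region, $\gamma=L(h)-2\pi h$. Here $L(h)$ is analytic in the energy and potential, and $E_0$ is concave and Lipschitz. Thus $\gamma$ is Lipschitz, and all its partial derivatives exist almost everywhere for the product of uniform measures.

Let $\hat G(\kappa)$ be the Fourier coefficients of the Green function $G_\theta(x,x)$ in the upper half-strip. They are real by symmetry. Define

$$B(\kappa)=\tfrac12[\hat G(\kappa)+\hat G(-\kappa)],\qquad\rho(\kappa)=\int\psi^2\cos2\pi\kappa x\Big/\int\psi^2 .$$

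The variation of $L$ is the mean of $\operatorname{Re}[G\,\delta(U-E)]$ [18]. With the variational principle for $E_0$, this gives

$$\zeta(\kappa):=\partial\gamma/\partial c_\kappa=B(0)\rho(\kappa)-B(\kappa)\ge0 .$$

*Strict positivity.* Suppose $\zeta(1)$ or $\zeta(r)$ tends to zero along a sequence approaching the critical point, and pass to a limit of $\rho$. Both $\psi^2$ and $G(x,x)$ are products of two solutions, so they satisfy $f'''=4(U-E_0)f'+2U'f$. The limiting even function $\zeta\ge0$ therefore satisfies

$$4\kappa(\pi^2\kappa^2-E_0)\zeta(\kappa)=\sum_{e=\pm1,\pm r}c_{|e|}(2\kappa-e)\zeta(\kappa-e).\tag{S12}$$

For $\kappa>1/2$, all coefficients on the right are positive. A zero at $1$ or $r$ thus spreads to all of $\Lambda$. Hence $B$ is bounded at the critical point.

Since $\hat G$ decays exponentially for $n(\kappa)<0$, it is bounded too. It also satisfies (S12), so $|\hat G(\kappa)|\lesssim(1+\kappa^2)^{-1}$. By Parseval's identity, the mean of $|G_\theta(0,0)|$ at height $y$ is then $O(y^{-1/2})$.

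Now take $k$ even and let $e_\pm(t)$ be the normalized invariant directions at level $k$. Then $G(x,x)=\pm(\ell_{k,x}e_+)(\ell_{k,x}e_-)$. By (S9), the quadratic forms (S7) satisfy

$$\int_i^{i+1}\big|b^{(k)}_\lambda(t)(e_+,e_-)\big|\,dt\le C_\lambda\,g^{3k/2}g^{-2k}\to0 .$$

This is impossible, because their limits span all quadratic forms.

So $\partial\gamma/\partial v_j\ge c>0$ almost everywhere in the nearby region $\gamma>0$. By Fubini's theorem and continuity, the integrated inequalities hold for the bichromatic lattice itself. Apply them from points with $\gamma>0$ tending to the critical point. This gives $\gamma\gtrsim s$, and the Lipschitz bound gives $\gamma\lesssim s$. ∎

## S5. Self-similarity

Take a sequence of systems and levels $k_i\to\infty$ with $g^{k_i}\gamma_i\to0$. Along a subsequence, the data at levels $k_i+k$ converge for every $k\in\mathbb Z$. We call the limit a *tower*. All its cocycles have $\gamma=0$.

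Besides $A^{(k)}$, $\Phi_k$, $R_k$, and $b^{(k)}$, we include two more limits. One is a reflection-even positive solution at $t=0$, with amplitudes $u^{(k)}$ normalized at level $0$. The other is the covector

$$\sigma_k=M_1(k)^{-1}\sum_{0\le x<F_{k+2}}\ell_{k,x}.$$

The $\sigma_k$ form a normal family. By (S6), $\max_{[0,1]}|\sigma_k|\asymp1$, and

$$\sigma_k(t_j)u_j^{(k)}\gtrsim|\sigma_k(t_j)|\,|u_j^{(k)}|,\qquad\sum_j|u_j^{(k-N)}|^{-2}\lesssim|u_i^{(k)}|^{-2}.\tag{S13}$$

The sum runs over the $\asymp g^N$ sites of level $k-N$ around site $i$ of level $k$.

**Lemma 8.** *The level-zero cocycles of any two towers $X$ and $Y$ are isomorphic.*

*Proof.* Suppose not. Then $X\otimes Y\simeq\mathrm{Hom}(X,Y)$ has no invariant section at any level. Its weights are $2,0,0,-2$, so by Lemma 3 its invariant functionals form a space of dimension four.

There are two independent invariant sections on each half-plane, the products of a stable and an unstable direction. Through (S2) they give four independent functionals, hence all of them.

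*An invariant measure.* At level $-N$, write $u(\lambda)=A_\lambda(0)u$ and form

$$\sum_{\lambda\in\Lambda,\ |\lambda'|\le J}u^X(\lambda)\otimes u^Y(\lambda)\,\delta_\lambda ,$$

normalized to total variation one per period. Since $\gamma=0$, the weights grow subexponentially, and the boundary terms are negligible along some sequence $J\to\infty$. We obtain a real measure $\mathfrak m$ that is invariant under $\Lambda$ and under reflection.

It follows that $\mathfrak m$ is the jump $C_+-C_-$ across $\mathbb R$ of invariant sections on the two half-planes. Reality and reflection make their four coefficients all comparable to $|\det C_+|^{1/2}$.

This quantity is bounded below uniformly in $N$. Otherwise $\mathfrak m$ would tend weakly to zero along a subsequence. But neighboring weights are comparable, so every interval carries a definite fraction of the weight. By the first inequality in (S13), the pairing of $\mathfrak m$ with a cutoff of $\sigma^X\otimes\sigma^Y$ is then bounded below.

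*The jump disappears.* The second inequality in (S13) and the Cauchy-Schwarz inequality give

$$\sum_j|u_j^{X,(-N)}|\,|u_j^{Y,(-N)}|\gtrsim g^{2N}\,|u_i^{X,(0)}|\,|u_i^{Y,(0)}| .$$

So, in the frames and coordinate of level $0$, the measure has mass $O(g^{-2N})$ per period. Rescaling the coordinate contributes a factor $g^N$ to the jump of $C_\pm$. That jump therefore has mass $O(g^{-N})$, while $\det C_+$ is unchanged.

Divide $C_\pm$ by their largest coefficient at level $0$, which is bounded below, and let $N\to\infty$. The limit is a nonzero invariant section without a jump, a contradiction. ∎

Apply Lemma 8 to a tower and its shift by one level. We obtain a cocycle $A_*$ with an isomorphism $\Phi_*:A_*\to A_*^\omega$ of determinant one. By Lemmas 1 and 2, every level of every tower is identified with $A_*$ by a uniformly bounded isomorphism, and the transitions become $\pm\Phi_*$.

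## S6. Exact moments

### A. Reduction to a finite matrix

Let $\mathcal H_p$ be the first cohomology of $\Lambda$ with values in entire forms of degree $p$ on $A_*$. That is, it consists of the solutions of (S8) modulo the telescoping solutions $F(t+\lambda)\circ A_\lambda(t)-F(t)$.

The difference operator with step $1$ is onto on entire functions. So $\mathcal H_p=\operatorname{coker}\mathcal D$, and the second cohomology vanishes. The zeroth cohomology vanishes by Lemma 1. Lemma 3 then gives

$$\dim\mathcal H_1=2,\qquad\dim\mathcal H_2=4,\qquad\dim\mathcal H_4=12 .$$

Renormalization acts by $(Tb)_\lambda(t)=b_{\omega\lambda}(\omega t)\circ\Phi_*(t)$. From now on, $m_p$ denotes its spectral radius on $\mathcal H_p$.

**Lemma 9.** *For $p=2,4$, $K^{-1}\ln M_p(K)\to\ln m_p$ as $\gamma\to0$.*

*Proof.* In a tower, $T^Nb^{(0)}=Q_Nb^{(N)}$, where $Q_N=\lim_iM_p(k_i+N)/M_p(k_i)$.

The forms $b^{(k)}$ lie in a compact set containing no telescoping solution. Indeed, (S5) would otherwise give

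$$\sum_{|j|\le J}|u_j|^p\lesssim|u_J|^p+|u_{-J}|^p,$$

which forces exponential growth although $\gamma=0$. So their classes have norm $\asymp1$, and $Q_N\lesssim N^{11}m_p^N$.

Conversely, $T$ is compact on the solutions of (S8). It thus has an eigenvector $\beta$ with an eigenvalue of modulus $m_p$. Expand $T^N\beta$ over the sites of level $0$, and apply (S5) at levels $0$ and $N$. This gives $m_p^N\lesssim Q_N$.

The constants are independent of $N$ and of the tower. By compactness, for each fixed $N$ the same bounds hold for $M_p(k+N)/M_p(k)$ whenever $k$ and $K-k$ are large. Multiply these bounds, and let first $K$ and then $N$ tend to infinity. ∎

Lemmas 6, 7, and 9 prove Eq. (2). It remains to compute $m_2$ and $m_4$. Obtaining transfer-operator spectra from cohomology has precedents, for instance Ref. [19].

### B. Duality

Let $\mathcal R$ be minus the action of reflection on $\mathcal H_p$. Let $\mathcal H_p^\circ$ consist of the classes that are trivial on both half-planes, where $b=dF_\pm$.

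On a half-plane, only weight zero has cohomology, and it is spanned by $\lambda\mapsto\lambda'$. Hence $\mathcal H_1^\circ=\mathcal H_1$. For even $p$, the two weight-zero functionals (S2) are independent by Lemma 1, so $\mathcal H_p^\circ$ has codimension two.

On the quotient, $T$ exchanges the half-planes. It has trace zero and eigenvalues of modulus $g$. For $p=4$ the weight-zero section $(e_+e_-)^2$ is canonical, so the eigenvalues are $g$ for $\mathcal R=1$ and $-g$ for $\mathcal R=-1$.

On $\mathcal H_p^\circ$ we define a bilinear form. The scalar cup product $b\cup\tilde b$ equals $d\xi$ for an entire cochain $\xi$, since the second cohomology vanishes. Set

$$\Omega(b,\tilde b)=[F_+\cup\tilde b-\xi]-[F_-\cup\tilde b-\xi],$$

where brackets denote the coefficient of the class $\lambda'$. This does not depend on the choices made. A unit $\varepsilon$ multiplies $\lambda'$ by $\varepsilon'$, and it exchanges the half-planes if $\varepsilon<0$. Thus

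$$\Omega(Tb,T\tilde b)=-g\,\Omega(b,\tilde b),\tag{S14}$$

and $\mathcal R$ preserves $\Omega$ for even $p$.

For representatives with $b_1=\tilde b_1=0$, the form $\Omega$ is a fixed multiple of the functional (S2) evaluated on $\tilde b_r$. If this functional vanishes on $\mathcal H_p^\circ$, it is a combination of the weight-zero functionals. After subtracting those sections, $F_\pm$ glue and $b$ is trivial. So $\Omega$ is nondegenerate.

For even $p$ it is also skew. On either contour,

$$\oint\big(\langle F,\mathcal D\tilde F\rangle+\langle\tilde F,\mathcal DF\rangle\big)=-\oint\langle b_r,\tilde b_r\rangle ,$$

and the right side is the same on both.

### C. Trace formula

The maps $T^n$ and $\mathcal RT^n$ correspond to $\varepsilon=\omega^n$ and $\varepsilon=-\omega^n$. At each fixed phase $t\in(1-\varepsilon)^{-1}\Lambda/\Lambda$, compose the corresponding isomorphism with the translation back to $t$. This gives a $2\times2$ matrix of trace $s_t$. Its determinant is $d=1$ for $T^n$ and $d=-1$ for $\mathcal RT^n$. For $n\ge1$, the trace on $\mathcal H_p$ is

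$$\frac1{1-\varepsilon}\sum_th_p(s_t),\qquad h_1=s,\quad h_2=s^2-d,\quad h_4=s^4-3ds^2+1.\tag{S15}$$

To prove this, compute the cohomology with the cellular complex of the torus whose fundamental group is $\Lambda$. The chain map consists of weighted composition operators $f(t)\mapsto M(t)f(\varepsilon t+\lambda)$. They are trace class on the Hardy space of a large disk, with trace $\operatorname{tr}M(t_*)/(1-\varepsilon)$ at the fixed point $t_*$ [20]. Their generalized eigenvectors for nonzero eigenvalues are entire. The alternating trace on the complex therefore equals the alternating trace on cohomology, where only degree one survives.

By the Reidemeister trace formula [21], each fixed phase occurs in this alternating sum with multiplicity $\operatorname{sgn}[(1-\varepsilon)(1-\varepsilon')]$. This is $-1$ for $\omega^n$ and $+1$ for $-\omega^n$. With the sign in the definition of $\mathcal R$, we obtain (S15).

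The number of fixed phases is $|(1-\varepsilon)(1-\varepsilon')|$. It is one for $T$, $\mathcal RT$, and $T^2$, five for $\mathcal RT^2$, and four for $T^3$ and $\mathcal RT^3$. In each case $\omega$ permutes the nonzero fixed phases transitively.

### D. Second moment

Let $a$ and $b$ be the values of $s_0$ for $T$ and $\mathcal RT$. On $\mathcal H_2^\circ$, the map $T$ has trace $r(a^2-1)$ and determinant $-g$. If $a=0$, then $m_2=g$, contrary to (S9). Hence $a\ne0$.

By Lemma 1, $\Phi_*$ and $R$ commute up to a sign. Since $a\neq0$, they commute. Therefore $b^2=a^2-4$, and $s_t$ is constant on each orbit of $\omega$.

On $\mathcal H_1$, (S15) gives $\operatorname{tr}T=ra$ and $\operatorname{tr}T^2=g(a^2-2)$. Since the trace is nonzero, (S14) gives $\det T=-g$. Thus $r^2a^2+2g=g(a^2-2)$, that is,

$$a^2=2g^2,\qquad b^2=2r .$$

The larger eigenvalue of $\Phi_*(0)$ therefore has modulus $\sqrt{g+\sqrt g}$. The eigenvalues on $\mathcal H_2^\circ$ solve $m^2-g^2m-g=0$, which proves $y_2=g^2$.

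### E. Fourth moment

Choose the sign of $\Phi_*$ so that $a=\sqrt2\,g$. On $\mathcal H_1$ we have $T^2=\sqrt2\,T+g$ and $\operatorname{tr}\mathcal RT=g^2b\neq\pm\sqrt2$. Thus $\mathcal R\ne\pm1$, and $\operatorname{tr}\mathcal R=0$. It follows that

$$\operatorname{tr}\mathcal RT^2=\sqrt2\,g^2b,\qquad\operatorname{tr}T^3=\sqrt2\,g^4,\qquad\operatorname{tr}\mathcal RT^3=(g+2)g^2b .$$

The corresponding values of $s_0$ are $ab$, $\sqrt5\,a$, and $g^3b$. By (S15), the values of $s_t$ at the nonzero fixed phases are $rab/2$, $a$, and $b$. This determines six traces for $p=4$.

| Map | $1/(1-\varepsilon)$ | $s_0^2$ | Other $s_t^2$ | Trace on $\mathcal H_4$ |
|---|---|---|---|---|
| $T$ | $r$ | $2g^2$ | none | $3g+3$ |
| $\mathcal RT$ | $g^2$ | $2r$ | none | $7g+5$ |
| $T^2$ | $g$ | $4g^2$ | none | $57g+36$ |
| $\mathcal RT^2$ | $g/\sqrt5$ | $4g$ | $r$ (4 times) | $25g+14$ |
| $T^3$ | $g/2$ | $10g^2$ | $2g^2$ (3 times) | $234g+144$ |
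| $\mathcal RT^3$ | $g^2/2$ | $2g^5$ | $2r$ (3 times) | $338g+210$ |

Project onto $\mathcal R=\pm1$ and remove the quotient eigenvalues $\pm g$. The traces $P_n$ of $T^n$ on the two parts of $\mathcal H_4^\circ$ are

$$\begin{aligned}\text{even:}&\quad(P_1,P_2,P_3)=(4g+4,\ 40g+24,\ 284g+176),\\ \text{odd:}&\quad(P_1,P_2,P_3)=(-g-1,\ 15g+10,\ -50g-32).\end{aligned}$$

Both parts are symplectic. By (S14), their eigenvalues form $n_\pm$ pairs $(m,-g/m)$, with $n_++n_-=5$. The variables $y=m-g/m$ have power sums

$$\pi_1=P_1,\qquad\pi_2=P_2-2gn_\pm,\qquad\pi_3=P_3-3gP_1 .$$

In the odd part $\pi_3\neq\pi_1^3$, so $n_-\ge2$. In the even part, the third elementary symmetric function is

$$\tfrac16(\pi_1^3-3\pi_1\pi_2+2\pi_3)=-4g^4-4g^3(3-n_+).$$

It would have to vanish if $n_+\le2$, and it does not. Hence $n_+=3$ and $n_-=2$.

The even power sums are then $4g+4$, $34g+24$, and $260g+164$. Newton's identities give Eq. (3), whose roots are approximately $8.193$, $3.295$, and $-1.016$.

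The odd part gives $y^2+g^2y-4g^2=0$, whose roots have modulus below $5$. Their cubes sum to $-44g-29$, which equals $\pi_3$ and checks the table.

The spectral radius $m_4$ therefore comes from the largest root of Eq. (3). This completes the proof of the Theorem. ∎
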